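# Exact local optima in smoothed polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a Las Vegas algorithm that finds an exact local optimum of any polynomial local search (PLS) problem with a linear objective. Its expected running time is polynomial when the weights carry Gaussian, uniform or other regular noise. In particular, local Max-Cut is solvable in smoothed polynomial time on every graph; the best previous bound was $\phi n^{O(\sqrt{\log n})}$. We also find exact pure Nash equilibria of arbitrary congestion games and network coordination games in smoothed polynomial time. The same method finds a nondegenerate local minimizer of a randomly tilted smooth function in $\mathrm{poly}+\log\log(1/\varepsilon)$ iterations, with no strict saddle assumption.

## 1. Introduction

Local Max-Cut asks for a cut that cannot be improved by moving one vertex. It is PLS-complete [SY], as is finding a pure equilibrium of a congestion game [FPT]. A long-standing question is whether such problems can be solved in polynomial time once their weights are randomly perturbed. Let $\phi$ bound the densities of the weights. The best previous results known to me are as follows.

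- **Local Max-Cut.** On arbitrary $n$-vertex graphs, Etscheid and Röglin [ER] proved the bound $\phi n^{O(\log n)}$ for the FLIP method. Chen, Guo, Vlatakis-Gkaragkounis, Yannakakis and Zhang [C+] improved it to $\phi n^{O(\sqrt{\log n})}$. Polynomial bounds hold for complete graphs [ABPW, BCC] and for logarithmic degree [ET, GGM]. I know of no better general bound for any algorithm, even with Gaussian or uniform noise.
- **Network coordination games.** With a constant number of strategies, the bound is polynomial on complete graphs and quasi-polynomial in general [BKM]. It is also polynomial on graphs of constant degree [GGM].
- **Congestion games.** Exact equilibria can be found in smoothed polynomial time in restricted classes [GGM]. For general games there is a smoothed approximation scheme [G].
- **General linear objectives.** Approximate local optima can be found in time polynomial in $1/\varepsilon$ [OPS]. Exact ones can be found under a separability condition [GGM].

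We obtain smoothed polynomial time for all these problems, with exact solutions and no structural restriction.

**The idea.** Our argument resembles the analysis of strict saddle functions by Goyens and Royer [GR], which we adapt for Theorem 3. There, every point either yields a decrease of *definite size, independent of the target accuracy*, or lies where the exact solution comes almost for free. Accuracy therefore drops out of the global iteration count.

Smoothed instances do not satisfy such a dichotomy. They can contain superpolynomially long sequences of tiny improvements [MS]. We create the dichotomy by letting the weights perform a random walk. Suppose $y$ improves on $x$, however slightly. Take one random step of the weights, and only then keep the better of $x$ and $y$. The expected gain is proportional to the step size. Since the objective is bounded, the current solution must be an *exact* local optimum at almost all times. Finally, we arrange that the walk passes through the true input at a uniformly random time.

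Two auxiliary devices are classical. Placing the data at a random position of a reversible chain is due to Besag and Clifford [BC]. Our way of skipping uneventful parts of the walk is a form of Muller's walk on spheres [Mu].

## 2. Model and results

Our model is essentially that of [GGM], with an optional unperturbed term. An instance consists of:

- a set $X$ of at most $2^b$ solutions, with a given start solution;
- maps $a:X\to\{0,\dots,M\}^d$ and $c:X\to[-B,B]$.

Here $b,d,M$ are positive integers. The cost of $x$ under weights $v\in\mathbb R^d$ is
$$F_v(x)=c(x)+v\cdot a(x).$$

An *improvement oracle* is a measurable map $I(x,v)$. It returns either $x$, or some $y$ with $F_v(y)<F_v(x)$ and $a(y)\ne a(x)$. The last condition is automatic in the usual case $c=0$. We call $x$ a *local optimum* for $v$ if $I(x,v)=x$.

The oracle has *fixed neighbourhoods* if there are sets $\mathcal N(x)$, independent of $v$, such that $I(x,v)=x$ exactly when $F_v(x)\le F_v(y)$ for all $y\in\mathcal N(x)$. These sets may be exponentially large, and the pivot rule is arbitrary.

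We use real arithmetic with uniform and Gaussian sampling. A *step* is one oracle call, including the evaluation of $a$ and $c$, together with $O(d)$ arithmetic operations.

Let $\phi\ge1$. The input $w\in\mathbb R^d$ is *$\phi$-regular* if its coordinates are independent and one of the following holds.

- **(N1)** Each $w_i$ has a density supported on $[-1,1]$ whose total variation on $\mathbb R$ is at most $2\phi$. This includes every unimodal density on $[-1,1]$ bounded by $\phi$.
- **(N2)** Each $w_i$ is Gaussian, with mean in $[-1,1]$ and standard deviation in $[1/\phi,1]$.

An adversary chooses the instance and the densities. The algorithm is given the instance, $w$ and $\phi$, but not the densities or their means.

**Theorem 1.** *For fixed neighbourhoods, there is a randomized algorithm that always returns an exact local optimum for $w$. If $w$ is $\phi$-regular, its expected number of steps is*
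$$\tilde O\big(\phi\,(1+B)\,M^2d^6b^5\big),$$
*where $\tilde O$ hides powers of $\log(2d\phi(1+B))$. If $w\ge0$, the oracle is called only on nonnegative weights.*

The next theorem allows neighbourhoods that depend on the weights, such as Kernighan–Lin. Its second part allows arbitrary bounded densities.

**Theorem 2.** *For any improvement oracle and any $\delta\in(0,1)$, an exact local optimum for $w$ can be found with probability at least $1-\delta$ in each of the following settings.*

*(a) If $w$ is $\phi$-regular, then $O\big(\phi(1+B+\|w\|_\infty)M^2d^3/\delta^2\big)$ steps suffice.*

*(b) If the $w_i\in[-1,1]$ are independent with arbitrary densities bounded by $\phi$, then $O\big(\phi(1+B)M^3d^5/\delta^4\big)$ steps suffice, given $O(dM/\delta)$ further independent samples from each density.*

Trying $\delta=1/2,1/4,\dots$ gives polynomial smoothed complexity in the tail-bound sense of Beier and Vöcking [BV].

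**Corollary.** *With $\phi$-regular weights, each of the following can be found exactly in expected time polynomial in $\phi$ and the size of the instance.*

1. *A local maximum cut of any graph, even when any fixed number of vertices may move at once.*
2. *A pure Nash equilibrium of a network coordination game, on any graph and with any number $k$ of strategies.*
3. *A pure Nash equilibrium of any explicitly given congestion game, or of any network congestion game with costs in $[0,1]$.*
4. *A single-flip local minimum of $c(x)+w\cdot x$ on $\{0,1\}^d$, for any polynomially bounded function $c$ given by an oracle.*

*Proof.* Apply Theorem 1 with $M=1$.

For (1), let $a(x)$ indicate the uncut edges. Then $d=|E|$ and $b=n$, which gives $\tilde O(\phi|E|^6n^5)$ steps.

For (2), the weights are the $|E|k^2$ payoff entries. Let $a(x)$ indicate the entries that the profile $x$ does not use. Then $F_w$ is a constant minus the potential of the game.

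For (3), let $w_{r,j}$ be the cost of resource $r$ at load $j$. Put $a(x)_{r,j}=1$ if the load of $r$ is at least $j$, and $0$ otherwise. Then $F_w$ is Rosenthal's potential. In a network, the oracle is a shortest-path computation with nonnegative lengths.

For (4), take $a(x)=x$. ∎

Our last result returns to smooth optimization. The standard bound for functions with Lipschitz Hessian is $O(\varepsilon^{-3/2})$ iterations [NP]. Bounds of order $\log\log(1/\varepsilon)$ are known for strict saddle functions [GR]. Recent smoothed bounds for Newton-type methods assume convexity or a related global condition [CC]. We need neither assumption.

**Theorem 3.** *Let $f:\mathbb R^d\to\mathbb R$ have an $L_H$-Lipschitz Hessian, and put $F_v(x)=f(x)+v\cdot x$. Let $L_H,B,D\ge1$, and suppose that for all $v\in[-1,1]^d$,*
$$F_v(0)-\inf F_v\le B,\qquad \{x:F_v(x)\le F_v(0)\}\subseteq[-D,D]^d .$$
*Let $w$ satisfy (N1), and let $\delta\in(0,1)$ and $\varepsilon\in(0,1/4]$. There are a number $\gamma=\Theta(\delta/(\phi d^2D))$ and a second-order method with the following guarantee. With probability at least $1-\delta$, after*
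$$\big\lceil 5BL_H^2/(\delta\gamma^3)\big\rceil+\big\lceil\log_2\log_2(1/\varepsilon)\big\rceil$$
*iterations it returns $x$ with $\|\nabla F_w(x)\|_2\le\varepsilon$ and $\|x-x^*\|_2\le\varepsilon$, where $x^*$ is a local minimizer of $F_w$ with $\nabla^2F_w(x^*)\succeq\gamma\,\mathrm{Id}$.*

**What is not claimed.** Our algorithms make local moves, but these need not improve the objective at $w$. The smoothed complexity of FLIP itself remains open. For arbitrary bounded densities, we need samples and prove only a tail bound, whereas the quasi-polynomial FLIP bounds need no samples. I have not optimized the exponents.

## 3. The walk

### 3.1 Reduction to a uniform input

Put $\rho=1/\lceil2d\phi\rceil$. Partition $\mathbb R^d$ into the cubes $q+[0,\rho)^d$ with $q\in\rho\mathbb Z^d$. For a cube $Q$, let $W(Q)=\max\{1,\sup_{v\in Q}\|v\|_\infty\}$.

**Lemma 4.** *If $w$ is $\phi$-regular, there is a distribution $\nu$ on cubes such that, for every measurable $\Psi\ge0$,*
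$$\mathbb E\,\Psi(w)\le e\cdot\mathbb E_{Q\sim\nu}\,\mathbb E_{v\sim\mathrm{Unif}(Q)}\Psi(v).$$
*Under (N1), $W(Q)=1$ almost surely. Under (N2), $\mathbb E_\nu W(Q)^2=O(\log 2d)$.*

*Proof.* Let $p_i$ be the density of $w_i$. In both cases its variation is at most $2\phi$. On each grid interval, let $p_i^*$ equal the essential supremum of $p_i$ there. This is at most the average of $p_i$ plus its variation on the interval. Hence
$$1\le\int p_i^*\le1+2\phi\rho\le1+1/d.$$
The function $\prod_ip_i^*$ dominates the density of $w$, is constant on cubes, and has integral at most $e$. Normalizing it gives $\nu$.

Under (N1), $\nu$ is supported on cubes inside $[-1,1]^d$, because $1/\rho$ is an integer. Under (N2), each normalized factor gives mass at most $2e^{-s^2/2}$ to $\{|v_i|>1+\rho+s\}$. A union bound over $i$ gives the moment estimate. ∎

Our algorithms work in the closure of the cube $Q=q+[0,\rho)^d$ that contains $w$. By Lemma 4, it suffices to analyse them for **$w$ uniform in a fixed cube $Q$**.

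### 3.2 Hiding the input in a reflected walk

Fix a real $N>0$ and an integer $T\ge1$. Put $h=\rho/N$, and identify $z\in[0,N]^d$ with the weights $v(z)=q+hz$.

Let $\pi(u)=\operatorname{dist}(u,2N\mathbb Z)$, applied coordinatewise. This map is even, $2N$-periodic and 1-Lipschitz, and it is the identity on $[0,N]$. The *reflected walk* is
$$Z_{t+1}=\pi(Z_t+g_{t+1}),$$
where the $g_t$ are independent standard Gaussian vectors.

If $U_t$ is an ordinary standard Gaussian random walk, then $\pi(U_t)$ is a reflected walk. Indeed, in each coordinate $\pi(u+g)=\pi(\pi(u)\pm g)$, with a sign that depends only on $u\bmod 2N$.

Given the input $w=v(z)$, make three independent random choices:

- a time $\tau$, uniform in $\{0,\dots,T-1\}$;
- a value $U_\tau$, obtained from $z$ by giving each coordinate a random sign;
- standard Gaussian increments $U_{t+1}-U_t$ for all $t\ge0$.

These determine every $U_t$. Put $Z_t=\pi(U_t)$.

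**Lemma 5.** *We have $v(Z_\tau)=w$. If $w$ is uniform in $Q$, then $(Z_t)$ is a reflected walk, each $Z_t$ is uniform, and the whole walk is independent of $\tau$.*

*Proof.* The first claim is immediate. Conditional on $\tau$ and the increments, $U_\tau$ is uniform modulo $2N$. So is its translate $U_0$. Thus $\tau$, the increments and $U_0\bmod 2N$ are independent, and the remaining claims follow. ∎

The walk can be generated on demand. First draw $U_0\sim\mathsf N(U_\tau,\tau\,\mathrm{Id})$. Suppose $U_t$ is the latest value drawn and $t+j\le\tau$. Then $U_{t+j}$ is conditionally Gaussian, with
$$\text{mean } U_t+\tfrac{j}{\tau-t}(U_\tau-U_t)\quad\text{and covariance }\tfrac{j(\tau-t-j)}{\tau-t}\,\mathrm{Id}.$$
So a jump of any adaptively chosen length costs $O(d)$ operations.

### 3.3 The decrease lemma

We first bound the effect of the boundary. For $u\in[0,N]$ and a scalar standard Gaussian $g$, define
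$$\kappa_1(u)=2\,\mathbb E\operatorname{dist}(u+g,[0,N])+\Pr(u+g\notin[0,N]),\qquad \kappa(z)=\sum_i\kappa_1(z_i).$$
Then $\kappa_1\le3$ and $\int_0^N\kappa_1\le2\,\mathbb E g_+^2+2\,\mathbb E g_+\le2$. Hence
$$\mathbb E\,\kappa(Z)\le 2d/N\quad\text{for uniform }Z.\tag{1}$$

Now start the walk at an arbitrary point. For $t\ge1$, the density of one coordinate of $Z_t$ is a sum of the $\mathsf N(0,t)$ density over two progressions of spacing $2N$. By unimodality, each progression contributes at most $1/(2N)+1/\sqrt{2\pi t}$. The density is therefore at most $1/N+1/\sqrt t$. So, from any start,
$$\sum_{t<T}\mathbb E\,\kappa(Z_t)\le d\,\big(3+2T/N+4\sqrt T\big).\tag{2}$$

**Lemma 6 (definite decrease).** *Let $\ell,\ell'$ be affine functions whose gradients $a,a'$ have sup norm at most $M$. Let $z\in[0,N]^d$ and $\eta\ge0$ satisfy $\ell'(z)\le\ell(z)+\eta$. If $Z'=\pi(z+g)$ for a standard Gaussian vector $g$, then*
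$$\mathbb E\min\{\ell(Z'),\ell'(Z')\}\le\ell(z)+\eta-\frac{\|a-a'\|_2}{\sqrt{2\pi}}+M\kappa(z).$$

*Proof.* Write $Z'=z+g+\xi$. The folding map is 1-Lipschitz and fixes $[0,N]$, so $|\xi_i|\le2\operatorname{dist}(z_i+g_i,[0,N])$. Thus $\mathbb E\|\xi\|_1\le\kappa(z)$. The minimum is at most
$$\ell(z)+\eta+\min\{a\cdot g,\,a'\cdot g\}+M\|\xi\|_1 .$$
Finally, $\min\{a\cdot g,a'\cdot g\}=a\cdot g-((a-a')\cdot g)_+$ has mean $-\|a-a'\|_2/\sqrt{2\pi}$. ∎

## 4. Proof of Theorems 1 and 2(a)

Following the walk one step at a time gives failure probability $O(1/N)$ at cost $O(N^2)$, up to factors independent of $N$. A polynomial *expected* time requires cost close to $N$. We achieve this by skipping ahead whenever the current solution is certified to be stable.

### 4.1 One stage

Stage $k\ge1$ uses the parameters
$$K=\lceil (W(Q)+B)/\rho\rceil,\qquad N=2^k,\qquad T=KN^2,\qquad L=\lceil2\ln(2dT)\rceil .$$
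Define
$$\ell_x(z)=F_{v(z)}(x)/h,\qquad C_x=\{z\in[0,N]^d: I(x,v(z))=x\}.$$
The affine function $\ell_x$ has gradient $a(x)$, and $|\ell_x|\le dMKN$ on $[0,N]^d$. With fixed neighbourhoods, $C_x$ is closed and convex. Testing membership in it takes at most one oracle call.

We define solutions $x_t$ and a set of times called *visits*. Time $0$ is a visit, and $x_0$ is the start solution. At a visit $t$, compute $y=I(x_t,v(Z_t))$ and choose a jump length $j$.

1. **If $y\ne x_t$,** set $j=1$. Let $x_{t+1}$ be whichever of $x_t$ and $y$ is cheaper under the new weights $v(Z_{t+1})$, keeping $x_t$ in a tie.
2. **If $y=x_t$,** let $j$ be the largest of $2,4,8,\dots$ for which all $2d$ points $Z_t\pm d\sqrt{Lj}\,e_i$ lie in $C_{x_t}$. If there is none, set $j=1$. Keep $x_{t+1}=\dots=x_{t+j}=x_t$.

The next visit is $t+j$. Always $j\le N^2\le T$, so $j$ takes at most $1+\log_2T\le L$ values. A visit therefore costs $O(dL)$ steps.

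This process is a function of the walk alone and does not refer to $\tau$. The stage simulates the visits before time $\tau$ and outputs $x_\tau$.

Call a time $t$ *bad* if $Z_t\notin C_{x_t}$, and a *reflection* if $Z_t+g_{t+1}\notin[0,N]^d$. If $\tau$ is not bad, then $x_\tau$ is an exact local optimum for $w$.

**Lemma 7.** *From any initial pair $(Z_0,x_0)$, the interval $[0,T)$ contains in expectation at most $34\,dMKN$ bad times and at most $9\,dKN$ reflections.*

*Proof.* By (2), $\sum_{t<T}\mathbb E\kappa(Z_t)\le9dKN$. This bounds the reflections.

Let $V_t=\ell_{x_t}(Z_t)$. At a bad visit, apply Lemma 6 to $\ell_{x_t}$ and $\ell_y$ with $\eta=0$. Here $\|a(x_t)-a(y)\|_2\ge1$. At all other times, apply it with $\ell=\ell'=\ell_{x_t}$. Conditional on the history up to time $t$, this gives
$$\mathbb E[V_{t+1}-V_t]\le-\tfrac13\mathbf 1\{t\text{ is a bad visit}\}+M\kappa(Z_t).$$
Sum over $t<T$ and use $V_0-V_T\le2dMKN$. The expected number of bad visits is at most $33\,dMKN$.

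Next consider a time $s$ strictly between consecutive visits $t$ and $t+j$. By convexity, $C_{x_t}$ contains the $\ell_1$ ball of radius $d\sqrt{Lj}$ around $Z_t$. Hence it contains the $\ell_\infty$ ball of radius $\sqrt{Lj}$.

The history up to $t$ determines whether $t$ is a visit and what $j$ is. Conditional on that history, the Gaussian tail bound and the Lipschitz property of folding show that $s$ is bad with probability at most $2de^{-L/2}\le1/T$. So the expected number of bad times that are not visits is at most $1$. ∎

**Lemma 8.** *Let $A=1000\,d^3L^2MKN$. From any initial pair, the expected number of visits in $[0,T)$ is at most $A$. The probability of more than $2Ak$ visits is at most $2^{-k}$.*

*Proof.* Fix a jump length $j$ and put $m=2d^2Lj$. At any visit $t$ with jump $j$, there is a point $p\notin C_{x_t}$ with $\|p-Z_t\|_2\le\sqrt m$. In case 1, take $p=Z_t$. In case 2, take a test point that fails for the value $2j$.

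Choose a closed halfspace that contains $p$ and is disjoint from $C_{x_t}$. Conditional on the history up to $t$, the point
$$Y=Z_t+g_{t+1}+\dots+g_{t+m}$$
lies in this halfspace with probability at least $\Pr(\mathsf N(0,1)\ge1)>1/7$.

When it does, the window $[t,t+m]$ contains a bad time or a reflection. Otherwise we would have $x_{t+m}=x_t$ and $Z_{t+m}=Y\notin C_{x_t}$, so $t+m$ would be bad.

Let $t_1$ be the first visit with jump $j$. Let $t_{i+1}$ be the first such visit after $t_i+m$. These are stopping times. Their windows are disjoint and cover all visits with jump $j$.

By Lemma 7, the expected number of these windows contained in $[0,T)$ is at most $7\cdot43\,dMKN$. At most one more starts before $T$. Each window contains at most $m/j+1\le3d^2L$ visits with jump $j$. Summing over the at most $L$ values of $j$ bounds the expected number of visits by
$$L\cdot3d^2L\cdot302\,dMKN\le A.$$

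At each visit the process restarts from its current pair, with a shorter horizon. By Markov's inequality, the conditional probability that more than $2A$ visits remain is at most $1/2$. Applying this $k$ times gives the tail bound. ∎

### 4.2 The algorithm

Abort stage $k$ if it needs more than $2Ak$ visits. Its cost is then always at most
$$O(dL\cdot Ak)=O\big(d^4MK\,kL^3\,2^k\big).\tag{3}$$
Since $\tau$ is uniform and independent of the process, Lemmas 7 and 8 give
$$\Pr(\text{stage }k\text{ fails})\le\frac{34\,dMKN}{T}+2^{-k}\le35\,dM\,2^{-k}.\tag{4}$$

Run stages $k=1,\dots,b$ with fresh randomness. Test each output by one oracle call at $w$, and stop at the first local optimum. If all stages fail, run ordinary local search at $w$, which takes at most $2^b$ steps. The answer is always correct.

Stage $k\ge2$ is reached only if stage $k-1$ fails. By (4), every stage $k$ is therefore reached with probability at most $70\,dM2^{-k}$. No independence between failures is needed. The final local search contributes $O(dM)$ to the expectation.

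Since $L=O(b+\log(dK))$, the bound (3) gives an expected total cost of
$$O\big(d^5M^2K\,b^2\,(b+\log(dK))^3\big)$$
for $w$ uniform in $Q$. Now $K=O(d\phi(1+B)W)$ and $W\log^3(2W)=O(W^2)$, where $W=W(Q)$. Averaging over $Q$ with Lemma 4 gives the bound of Theorem 1.

All oracle calls use weights in the closure of $Q$. These are nonnegative if $w\ge0$. ∎

If $\phi$ is unknown, interleave the runs for $\phi=2^i$, giving run $i\ge1$ a share of time proportional to $i^{-2}$. This loses a factor $O(\log^2 2\phi)$.

**Proof of Theorem 2(a).** Run one stage in which every jump has length $1$, with no abort. Every time is then a visit, and the bound on bad visits in Lemma 7 does not use convexity. By Lemmas 4 and 5, the failure probability is at most $33e\,dM/N$. Let $N$ be the least power of two that makes this at most $\delta$. The cost is $O(T)=O(KN^2)$. ∎

## 5. Arbitrary bounded densities: proof of Theorem 2(b)

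We replace the Gaussian walk by a walk on sampled values. Put
$$N=\lceil3dM/\delta\rceil,\qquad \lambda=\frac{\delta}{3dN^2\phi},\qquad T=\Big\lceil\frac{12d(B+dM)}{\lambda\delta}\Big\rceil .$$

For each $i$, draw $N-1$ samples from the density of $w_i$. Sort them together with $w_i$ into a list $S_i$. Abort if some list has two entries at distance less than $\lambda$. This has probability at most $d\binom N2\,2\lambda\phi\le\delta/3$.

Condition on lists that do not cause an abort. By exchangeability and independence, $w$ is uniform on $S=\prod_iS_i$.

Define a Markov chain on $S$. Choose a coordinate $i$ and a direction, up or down, uniformly at random. If the current entry has a neighbour in $S_i$ in that direction, at distance $\Delta$, move there with probability $\lambda/\Delta$. Otherwise stay. The transition matrix is symmetric.

Choose $\tau$ uniformly in $\{0,\dots,T-1\}$. Run the chain from $w$ for $\tau$ steps, and reverse the path to get $v_0,\dots,v_\tau=w$. Given $\tau$, this is distributed as the first $\tau$ steps of the stationary chain.

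Starting from $x_0$, set $y_t=I(x_t,v_t)$, and let $x_{t+1}$ be the cheaper of $x_t$ and $y_t$ under $v_{t+1}$. Output $x_\tau$. The failure probability is $\frac1T\sum_{t<T}\Pr(y_t\ne x_t)$, computed for the stationary chain.

Write $V_t=F_{v_t}(x_t)$, $a=a(x_t)$ and $a'=a(y_t)$. Since $F_{v_t}(y_t)\le V_t$,
$$V_{t+1}-V_t\le\min\{a\cdot(v_{t+1}-v_t),\ a'\cdot(v_{t+1}-v_t)\}.$$
In the conditional expectation of the right side, the gap $\Delta$ cancels:

- The upward move in coordinate $i$ contributes $\frac\lambda{2d}\min\{a_i,a_i'\}\ge0$, or zero at the top of $S_i$.
- The downward move contributes $-\frac\lambda{2d}\max\{a_i,a_i'\}$, or zero at the bottom of $S_i$.

Each coordinate is at the bottom of its list with probability $1/N$. Also $\|a-a'\|_1\ge1$ whenever $y_t\ne x_t$. Hence
$$\mathbb E[V_{t+1}-V_t]\le\frac\lambda{2d}\Big(\frac{dM}N-\Pr(y_t\ne x_t)\Big).$$
Summing over $t<T$ and using $|V_t|\le B+dM$ gives
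$$\frac1T\sum_{t<T}\Pr(y_t\ne x_t)\le\frac{dM}N+\frac{4d(B+dM)}{\lambda T}\le\frac{2\delta}3 .$$
Including aborts, the failure probability is at most $\delta$. The cost is $O(T)=O(\phi(1+B)M^3d^5/\delta^4)$. ∎

## 6. Smooth functions: proof of Theorem 3

Use the walk of Section 3, with
$$\gamma=\frac{\delta\rho}{720\,dD},\qquad r=\frac\gamma{L_H},\qquad h=6\gamma r,\qquad N=\frac\rho h,\qquad T=\Big\lceil\frac{5B}{\delta\gamma r^2}\Big\rceil .$$
Norms in this section are Euclidean unless marked otherwise.

Given $x$ and $v$, write $G=\nabla F_v(x)$ and $H=\nabla^2f(x)$. Solve the trust-region subproblem on the sphere,
$$\min_{\|s\|=r}\ G\cdot s+\tfrac12s^{\mathsf T}Hs .$$
If the minimum exceeds $\gamma r^2$, call $x$ *certified* for $v$ and put $y=x$. Otherwise put $y=x+s$ for a minimizer $s$. In the latter case, Taylor's theorem gives
$$\|y-x\|=r,\qquad F_v(y)\le F_v(x)+\gamma r^2+\tfrac16L_Hr^3=F_v(x)+\tfrac76\gamma r^2.\tag{5}$$
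This case covers the large-gradient and negative-curvature regions of [GR]. It also covers the degenerate points that their assumption excludes.

**Global phase.** Let $x_0=0$. At time $t$, compute $y_t$ as above from $x_t$ and $v(Z_t)$. Let $x_{t+1}$ be the cheapest of $x_t$, $y_t$ and $0$ under $v(Z_{t+1})$. Including $0$ ensures $\|x_t\|_\infty\le D$, and hence $\|y_t\|_\infty\le2D$.

The function $\ell_x(z)=F_{v(z)}(x)/h$ is affine in $z$ with gradient $x$. Put $V_t=\ell_{x_t}(Z_t)$ and apply Lemma 6 with $M=2D$. If $x_t$ is not certified, (5) lets us take $\eta=7r/36$. Since $1/\sqrt{2\pi}-7/36>1/5$, the bound (1) gives
$$\mathbb E[V_{t+1}-V_t]\le-\frac r5\Pr(x_t\text{ is not certified for }v(Z_t))+\frac{4dD}N .$$
Also $V_0-V_T\le B/h$, because $F_v(0)=f(0)$ for every $v$. Summing over $t<T$ and applying Lemma 5 gives
$$\Pr(x_\tau\text{ is not certified for }w)\le\frac{120\,dD\gamma}\rho+\frac{5B}{6\gamma r^2T}\le\frac\delta3 .$$
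By Lemma 4, this probability is at most $\delta$ under (N1).

**Local phase.** Suppose $x=x_\tau$ is certified for $w$. Testing $s=\pm ru$ for a unit vector $u$ gives
$$\tfrac12r^2\,u^{\mathsf T}Hu-r|G\cdot u|>\gamma r^2 .\tag{6}$$
Hence $H\succ2\gamma\,\mathrm{Id}$. Since $L_Hr=\gamma$, we have $\nabla^2f\succeq\gamma\,\mathrm{Id}$ on the ball of radius $r$ around $x$.

Let $s_0=-H^{-1}G$ be the Newton step. If $s_0\ne0$, take $u=s_0/\|s_0\|$. Then $|G\cdot u|=\|s_0\|\,u^{\mathsf T}Hu$, so (6) gives $\|s_0\|<r/2$.

Run Newton's method on $F_w$ from $x$, with steps $s_0,s_1,\dots$. After step $s_j$, the gradient has norm at most $L_H\|s_j\|^2/2$. As long as the iterates stay in the ball, it follows that $\|s_{j+1}\|\le\|s_j\|^2/(2r)$. By induction,
$$\|s_j\|\le2r\,4^{-2^j}.$$
These bounds sum to less than $2r/3$, so the iterates never leave the ball.

The iterates therefore converge to a point $x^*$ with zero gradient and Hessian at least $\gamma\,\mathrm{Id}$. After $j\ge1$ steps, the distance to $x^*$ is at most $3r\,4^{-2^j}$, and the gradient norm is at most $2\gamma r\,4^{-2^j}$. Both are at most $\varepsilon$ for $j=\lceil\log_2\log_2(1/\varepsilon)\rceil$. ∎
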